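\documentclass[leqno,11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\tg}{\mathfrak t}
\newcommand{\ag}{\mathfrak a}
\newcommand{\q}{\mathfrak q}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Convex hulls of coadjoint orbits and unitary representations of real reductive groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\tableofcontents}

\section{Introduction}

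Let $G$ be a real reductive Lie group with maximal compact subgroup $K$. When $G=K$, the irreducible representations are the spin quantizations of the regular admissible coadjoint orbits, and Paradan and Vergne \cite{PV} showed that the relations between admissible orbits are governed by a sharp inequality on distances. When $G$ is not compact, the unitary dual is not known in general. One of the main constraints on it is again an inequality on distances, the Dirac inequality of Parthasarathy. In this article we strengthen it to an inclusion between convex hulls of coadjoint orbits, and we deduce the conjectures of Salamanca-Riba and Vogan \cite{SV} on the structure of the unitary dual.

Let $\g=\kk\oplus\p$ be the complexified Cartan decomposition, $S$ the spinor module of $\p$, and $W$ the Weyl group of $\g$. To a regular admissible orbit $K\tau$ of a cover of $K$ corresponds the irreducible representation $\pi_\tau$ with infinitesimal character $\tau$. We say that $\tau$ is a \emph{spin type} of a representation $X$ if $\pi_\tau$ occurs in $X\otimes S$. If $X$ is unitary with real infinitesimal character $\Lambda$, Parthasarathy's inequality \cite{Pa} states that $\|\Lambda\|\leq\|\tau\|$ for every spin type $\tau$. Our main result replaces the ball by a polytope.

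\begin{theo}[The convex Dirac inequality]\label{A}
Let $X$ be an irreducible unitary representation of $G$ with infinitesimal character $\Lambda$, and let $\tau$ be a spin type of $X$. Then $\re\Lambda$ belongs to the convex hull of $W\tau$.
\end{theo}

This sharpening was conjectured in \cite[Section 7]{SV}. It is optimal for every $\tau$, as the vertices are attained (Proposition \ref{sharp}). Its classical counterpart is Ky Fan's theorem \cite{F}: the real parts of the eigenvalues of a matrix are majorized by the eigenvalues of its Hermitian part.

We obtain Theorem \ref{A} from a statement in which no positivity is assumed.

\begin{theo}\label{B}
Let $X$ be an irreducible $(\g,K)$-module with a nondegenerate invariant Hermitian form. If $\re\Lambda$ does not belong to the convex hull of $W\tau$, then the induced form on $\Hom_\kk(\pi_\tau,X\otimes S)$ has as many positive squares as negative squares.
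\end{theo}

Salamanca-Riba and Vogan proposed to reduce the unitary dual to the representations whose lowest $K$-types are \emph{unitarily small} (Definition \ref{defsmall}). Up to their central part, these $K$-types are finite in number. We prove that this reduction holds.

\begin{theo}\label{C}
Conjectures 5.7 and 0.6 of \cite{SV} are true for every group in Harish-Chandra's class, linear or not. That is:

$\bullet$ Let $X$ be an irreducible Hermitian module containing a unitarily small $K$-type, with central part $\mu_z$. If $\re\Lambda\notin\mu_z+\conv(W\rho)$, then the form of $X$ is indefinite on the unitarily small $K$-types.

$\bullet$ The bijection $\Pi_h^{\lambda_u}(G(\lambda_u))\to\Pi_h^{\lambda_u}(G)$ of \cite{SV} restricts to a bijection between unitary representations.
\end{theo}

Let us recall what was known. A version of the first point with a ball in place of the polytope is \cite[Proposition 7.18]{SV}. Huang and Pand\v zi\'c \cite{HP} proved that $\Lambda\in W\tau$ when $\pi_\tau$ occurs in the Dirac cohomology. Wong \cite{Wo} proved Theorem \ref{C} for $U(p,q)$. Using Hodge theory, Davis and Mason-Brown \cite{DM} proved another reduction for algebraic groups, the fundamental parallelepiped conjecture. Their theorem bounds the infinitesimal characters of unitary representations, and so overlaps with Theorem \ref{C}. It does not compare $\Lambda$ with the $K$-types, and it does not locate the $K$-types on which a form is indefinite. In the last section we prove a second inequality (Proposition \ref{translate}), which gives their reduction without Hodge theory and for non linear groups as well.

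\begin{theo}\label{D}
Let $G$ be connected, and let $X$ be irreducible and unitary with real dominant infinitesimal character $\Lambda$. Either $\langle\Lambda,\alpha^\vee\rangle\leq1$ for every simple root $\alpha$, or $X$ is cohomologically induced, in the good range, from a unitary representation of a proper $\theta$-stable Levi subgroup.
\end{theo}

The proof of Theorem \ref{B} is short. When $\|\Lambda\|>\|\tau\|$, the Dirac operator exchanges positive and negative vectors, so the signature is zero. Unlike positivity, the vanishing of a signature is a linear condition, and it can be carried across reducibility points by Vogan's formula \cite{V}. The algorithm of \cite{V,ALTV} deforms the Langlands parameter to zero. We deform it to infinity, and it never enters the polytope on the way. Deformation to infinity followed by the Dirac inequality is a known device when no reducibility affects the $K$-types under study; see \cite{Wo}. Here all reducibility points are allowed.

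\begin{center}\bf Notations\end{center}

\begin{itemize}
\item $G$ is a reductive group in Harish-Chandra's class, with Cartan involution $\theta$. We assume that $G$ is connected; Remark \ref{disconnected} removes this assumption from Theorems \ref{A}--\ref{C}. Real Lie algebras carry the index $0$.

\item $\langle\cdot,\cdot\rangle$ is a nondegenerate invariant symmetric bilinear form on $\g$, invariant under $\theta$ and positive definite on $i\kk_0\oplus\p_0$. We use it to identify $\g$ with $\g^*$.

\item For a $\theta$-stable Cartan subalgebra $\h'=\tg'\oplus\ag'$, we set $\h'_\R=i\tg'_0\oplus\ag'_0$. Real and imaginary parts of infinitesimal characters are taken with respect to $\h'_\R$.

\item $\h=\tg\oplus\ag$ is a Cartan subalgebra such that $\tg$ is a Cartan subalgebra of $\kk$. The Weyl groups of $\g$ and $\kk$ are $W$ and $W_K$. The half sums of positive roots are $\rho$ and $\rho_c$.

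\item $V_\mu$ is the irreducible $\kk$-module with highest weight $\mu$, and $\pi_\tau=V_{\tau-\rho_c}$.

\item $S_E$ is the spinor module of a Euclidean space $E$, and $S=S_\p$. As a module over $\mathfrak{so}(E)$, it is self-dual. Up to multiplicities, $S_{E\oplus E'}=S_E\otimes S_{E'}$.

\item A \emph{Hermitian module} is a $(\g,K)$-module of finite length with a nondegenerate invariant Hermitian form. On an irreducible module, such a form is unique up to a real scalar.
\end{itemize}

\section{Convex hulls of coadjoint orbits}

Let $U$ be the compact group of inner automorphisms of $\g$ generated by $\kk_0\oplus i\p_0$. It acts on the Euclidean space $i\kk_0\oplus\p_0$, and we regard its orbits as coadjoint orbits of $U$. Each orbit meets each $\h'_\R$ in an orbit of the Weyl group. Thus the real part of an infinitesimal character is a coadjoint orbit of $U$, whatever Cartan subalgebra is used to write it.

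\begin{defi}
For $x,y\in i\kk_0\oplus\p_0$, we write $x\preceq y$ if $x$ belongs to the convex hull of the orbit $Uy$.
\end{defi}

This relation is transitive, it depends only on the two orbits, and it implies $\|x\|\leq\|y\|$.

\begin{lem}\label{convex}
Let $\h'$ be a $\theta$-stable Cartan subalgebra, with Weyl group $W'$.
\begin{enumerate}
\item The orthogonal projection $x$ of $y$ on $\h'_\R$ satisfies $x\preceq y$.
\item For $x,y\in\h'_\R$, we have $x\preceq y$ if and only if $x\in\conv(W'y)$.
\item Let $t\geq1$. If $\lambda-t\nu$ and $\lambda+t\nu$ lie in the same orbit, then $\lambda+\nu\preceq\lambda+t\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
The projection on $\h'_\R$ is the average over a maximal torus of $U$, which gives the first point. The second is Kostant's convexity theorem \cite{Ko}. For the third, $\lambda+\nu$ lies on the segment joining $\lambda-t\nu$ to $\lambda+t\nu$.
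\end{proof}

\begin{exam}
For $G=Sp(4,\R)$ we have $\rho=(2,1)$. The condition $x\preceq\rho$ defines the octagon $|x_1|\leq2$, $|x_2|\leq2$, $|x_1|+|x_2|\leq3$. Parthasarathy's inequality for $\tau=\rho$ only sees the circumscribed disc.
\end{exam}

\section{Spin types and signatures}

We fix an inner product on $S$ for which the Clifford multiplications $c(Y)$, $Y\in\p_0$, are skew-Hermitian, with $c(Y)^2=-\|Y\|^2$.

\begin{defi}
For a $(\g,K)$-module $X$ of finite length, let
$$N_\tau(X)=\Hom_\kk(\pi_\tau,X\otimes S).$$
An invariant Hermitian form on $X$ induces a Hermitian form on this finite dimensional space. We denote by $\sigma_\tau(X)$ its number of positive squares minus its number of negative squares.
\end{defi}

If the form has $p_\mu$ positive and $q_\mu$ negative squares on $\Hom_K(V_\mu,X)$, then
\begin{equation}\label{linear}
\sigma_\tau(X)=\sum_\mu\,[\pi_\tau\otimes S:V_\mu]\,(p_\mu-q_\mu).
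\end{equation}
The sum is finite. If $X$ is unitary, then $\sigma_\tau(X)=\dim N_\tau(X)$. So Theorem \ref{B} implies Theorem \ref{A}.

\begin{lem}\label{witt}
Let $X$ be a Hermitian module. If $\sigma_\tau(Y)=0$ for every composition factor $Y$ of $X$ which is Hermitian, then $\sigma_\tau(X)=0$.
\end{lem}

\begin{proof}
We argue by induction on the length. Let $Y$ be an irreducible submodule. If the form is nondegenerate on $Y$, then $X=Y\oplus Y^\perp$. Otherwise $Y$ is isotropic. Then $Y^\perp/Y$ is Hermitian, and it has the same numbers $p_\mu-q_\mu$ as $X$.
\end{proof}

The next lemma is Parthasarathy's argument, written for an indefinite form.

\begin{lem}\label{dirac}
Let $X$ be an irreducible Hermitian module with infinitesimal character $\Lambda$. If $\|\re\Lambda\|^2-\|\operatorname{Im}\Lambda\|^2>\|\tau\|^2$, then $\sigma_\tau(X)=0$.
\end{lem}

\begin{proof}
Let $(Y_j)$ be an orthonormal basis of $\p_0$, and let $D=\sum_jY_j\otimes c(Y_j)$. The operator $D$ is self-adjoint on $X\otimes S$ and commutes with $\kk$, so it acts on $N_\tau(X)$. By Parthasarathy's formula \cite{Pa,HP}, its square is there the scalar $d=\|\tau\|^2-\langle\Lambda,\Lambda\rangle$. The Casimir operator is self-adjoint, so $d$ is real, and the hypothesis says that $d<0$. We have $(Dv,Dv)=d\,(v,v)$. Thus the invertible operator $D$ sends positive subspaces to negative subspaces, and negative subspaces to positive ones.
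\end{proof}

We now prove the inequality for tempered representations. Let $MAN$ be a parabolic subgroup with $MA$ stable under $\theta$, and let $\delta$ be a discrete series of $M$. We write $\mathfrak m=\kk_M\oplus\p_M$. After conjugation by $K$, we may assume that $\tg$ contains a compact Cartan subalgebra $\tg_M$ of $\mathfrak m$. Let $\lambda\in i\tg_{M,0}$ be the Harish-Chandra parameter of $\delta$.

\begin{lem}\label{tempered}
If $\pi_\tau$ occurs in $\operatorname{Ind}_{K\cap M}^K(\delta)\otimes S$, then $\lambda\preceq\tau$.
\end{lem}

\begin{proof}
By Frobenius reciprocity, $\pi_\tau\otimes S$ contains a $\kk_M$-type $F$ of $\delta$. The restriction of $\delta$ to the identity component of $M$ is a sum of discrete series with conjugate parameters. We take for $\lambda$ the parameter of a summand containing $F$, and we choose the positive roots of $\mathfrak m$ making $\lambda$ dominant. Let $\rho_c^M$ and $\rho_n^M$ be the compact and noncompact half sums. The highest weight of $F$ is $\lambda-\rho_c^M+\rho_n^M$ plus a sum of positive roots \cite[Chapter 6]{Wa}.

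We have the orthogonal decompositions
$$\p=\p_M\oplus\operatorname{Lie}(A)_{\mathbb C}\oplus(1-\theta)\mathfrak n,\qquad \kk=\kk_M\oplus(1+\theta)\mathfrak n.$$
Their last summands are isometric $\kk_M$-modules, and $\kk_M$ acts trivially on $\operatorname{Lie}(A)$. So $S$ restricts to $\kk_M$ as a multiple of $S_{\p_M}\otimes S_{\kk/\kk_M}$. Hence some irreducible $\kk_M$-module $F'$ occurs both in $\pi_\tau\otimes S_{\kk/\kk_M}$ and in $F\otimes S_{\p_M}$. Let $\tau'-\rho_c^M$ be its highest weight.

Every weight of $S_{\p_M}$ is $-\rho_n^M$ plus a sum of positive roots. Therefore $\tau'-\lambda$ is a sum of positive roots of $\mathfrak m$. As $\lambda$ is dominant, it lies in the convex hull of the orbit of $\tau'$ under the Weyl group of $\mathfrak m$. So $\lambda\preceq\tau'$.

On the other hand, $\tau'$ is a weight of $F'\otimes S_{\kk_M}$. It is thus the restriction to $\tg_M$ of a weight $y$ of $\pi_\tau\otimes S_\kk$. Such a weight lies in
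$$\conv\big(W_K(\tau-\rho_c)\big)+\conv(W_K\rho_c)=\conv(W_K\tau),$$
so $y\preceq\tau$. Since $y$ is orthogonal to $\p$, its projection on $i\tg_{M,0}\oplus\operatorname{Lie}(A)$ is $\tau'$. Lemma \ref{convex} gives $\tau'\preceq y$, and finally $\lambda\preceq\tau$.
\end{proof}

\section{The convex Dirac inequality}

Let us recall the Langlands classification \cite[Chapter IV]{BW}, \cite[Chapter 5]{Wa}. Consider triples $(P,\delta,\nu)$, where $P=LN$ is a parabolic subgroup with $\theta$-stable Levi factor $L=MA$, $\delta$ is an irreducible tempered unitary representation of $L$, and $\nu\in\operatorname{Lie}(A)$ is strictly dominant for $N$. Let $I(P,\delta,\nu)$ be the module obtained from $\delta\otimes e^\nu$ by normalized induction.

\begin{enumerate}
\item[(L1)] The standard intertwining integral $I(P,\delta,\nu)\to I(\bar P,\delta,\nu)$ converges, and it is analytic in $\nu$ in the compact picture. Its kernel is the unique maximal submodule. We denote the quotient by $J(P,\delta,\nu)$. Every irreducible module is of this form, and the triple is unique up to conjugation by $K$.

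\item[(L2)] Every composition factor $J(P',\delta',\nu')$ of this kernel has $\|\nu'\|<\|\nu\|$. (This follows from \cite[IV.4.13]{BW}.)

\item[(L3)] The representation $\delta$ is a summand of a representation unitarily induced from a discrete series twisted by a unitary character. If $\lambda$ is the Harish-Chandra parameter of this discrete series, then $\lambda$ is orthogonal to $\nu$, and $\re\Lambda=\lambda+\nu$.
\end{enumerate}

\begin{defi}
The \emph{height} of $X=J(P,\delta,\nu)$ is $\ell(X)=\|\lambda\|$. Thus
$$\ell(X)^2=\|\re\Lambda\|^2-\|\nu\|^2.$$
\end{defi}

Up to conjugation, $\lambda$ ranges over finitely many translates of lattices. So the height takes finitely many values in any bounded interval. By (L2), the composition factors of the maximal submodule of $I(P,\delta,\nu)$ have strictly greater height than $J(P,\delta,\nu)$.

Now let $X=J(P,\delta,\nu)$ be Hermitian. For $t>0$, we set $I_t=I(P,\delta,t\nu)$ and $J_t=J(P,\delta,t\nu)$. Their infinitesimal character $\Lambda_t$ has real part $\lambda+t\nu$, and its imaginary part does not depend on $t$. In the compact picture, all the $I_t$ are realized on the same $K$-module $\mathcal I$, and $\g$ acts by operators which are polynomial in $t$.

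The first point below is the construction of Knapp and Zuckerman \cite{KZ}, and the third is Vogan's wall-crossing formula \cite[Section 3]{V}. We include the arguments.

\begin{prop}\label{deform}
\begin{enumerate}
\item The module $J_t$ is Hermitian for every $t>0$.
\item For $t\geq1$, we have $\re\Lambda\preceq\re\Lambda_t$.
\item Let $t_0>0$. Assume that $\sigma_\tau(Y)=0$ for every irreducible Hermitian module $Y$ with infinitesimal character $\Lambda_{t_0}$ and height $\ell(Y)>\ell(X)$. Then $|\sigma_\tau(J_t)|$ is constant for $t$ near $t_0$.
\end{enumerate}
\end{prop}

\begin{proof}
The Hermitian dual of $I_t$ is $I(P,\delta,-t\nu)$, by integration over $K$. The Hermitian dual of $X$ is therefore $J(\bar P,\delta,-\nu)$. By uniqueness in (L1), some $w\in K$ conjugates $(\bar P,\delta,-\nu)$ to $(P,\delta,\nu)$. It gives an isomorphism
$$T:I(\bar P,\delta,t\nu)\longrightarrow I(P,\delta,-t\nu),$$
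which is independent of $t$ in the compact picture. Composing $T$ with the intertwining integral, we obtain an invariant sesquilinear form $b_t$ on $I_t$. It is analytic in $t$, and it descends to a nondegenerate form on $J_t$. By Schur's lemma, $b_t$ is a scalar multiple of a Hermitian form. This proves the first point.

Moreover $J_t$ embeds in $I(P,\delta,-t\nu)$. Comparing infinitesimal characters, we see that $\lambda+t\nu$ and $\lambda-t\nu$ lie in the same orbit. The second point follows from Lemma \ref{convex}.

Let us prove the third point. Choose $f_0\in\mathcal I$ with $b_{t_0}(f_0,f_0)\neq0$, and divide $b_t$ by $b_t(f_0,f_0)$. Near $t_0$, we now have an analytic family of Hermitian forms. Let $\mathcal I^k$ be the set of values $f(t_0)$, where $f$ is an analytic germ with values in a finite dimensional subspace of $\mathcal I$, such that $b_t(f(t),g)=O((t-t_0)^k)$ for all $g\in\mathcal I$. The invariance of $b_t$ shows that $\mathcal I^k$ is a submodule of $I_{t_0}$, and that
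$$\lim_{t\to t_0}(t-t_0)^{-k}\,b_t(f(t),g(t))$$
defines an invariant Hermitian form on $\mathcal I^k$.

On each $K$-isotypic component, an analytic change of basis makes $b_t$ diagonal, with entries $0$ or $\pm(t-t_0)^k$. It follows that the radical of the form on $\mathcal I^k$ is $\mathcal I^{k+1}$. Since only finitely many $K$-types enter (\ref{linear}), it also follows that, for $t\neq t_0$ near $t_0$,
$$\sigma_\tau(J_t)=\sum_{k\geq0}\operatorname{sign}(t-t_0)^k\,\sigma_\tau(\mathcal I^k/\mathcal I^{k+1}).$$
The term $k=0$ is $\sigma_\tau(J_{t_0})$. For $k\geq1$, the Hermitian module $\mathcal I^k/\mathcal I^{k+1}$ is a subquotient of the maximal submodule of $I_{t_0}$. Its composition factors have infinitesimal character $\Lambda_{t_0}$ and height greater than $\ell(J_{t_0})=\ell(X)$. By Lemma \ref{witt}, all these terms vanish.
\end{proof}

We can now prove Theorems \ref{A} and \ref{B}.

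\begin{theo}\label{main}
Let $X$ be a Hermitian module with infinitesimal character $\Lambda$. If $\sigma_\tau(X)\neq0$, then $\re\Lambda\preceq\tau$.
\end{theo}

\begin{proof}
Fix $\tau$. By Lemma \ref{witt}, it is enough to consider irreducible modules. Call an irreducible Hermitian module \emph{bad} if $\sigma_\tau\neq0$ and $\re\Lambda\not\preceq\tau$. Suppose that bad modules exist.

Let $X=J(P,\delta,\nu)$ be bad. As a $K$-module, $X$ is contained in the representation induced from the discrete series of (L3). Since $N_\tau(X)\neq0$, Lemma \ref{tempered} gives $\lambda\preceq\tau$. This has two consequences. First, $\nu\neq0$. Second, $\ell(X)\leq\|\tau\|$, so the heights of the bad modules form a finite set. We choose $X$ bad of maximal height.

Let $t_0\geq1$. By the second point of Proposition \ref{deform} and by transitivity, $\re\Lambda_{t_0}\not\preceq\tau$. An irreducible Hermitian module with infinitesimal character $\Lambda_{t_0}$ and height greater than $\ell(X)$ is not bad, so it has $\sigma_\tau=0$. The third point of Proposition \ref{deform} then applies at every $t_0\geq1$. Hence $|\sigma_\tau(J_t)|$ is constant on $[1,+\infty)$.

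As $\nu\neq0$, the number
$$\|\re\Lambda_t\|^2-\|\operatorname{Im}\Lambda_t\|^2=\|\lambda\|^2+t^2\|\nu\|^2-\|\operatorname{Im}\Lambda\|^2$$
tends to $+\infty$ with $t$. By Lemma \ref{dirac}, $\sigma_\tau(J_t)=0$ for large $t$. So $\sigma_\tau(X)=0$, which is a contradiction.
\end{proof}

\begin{exam}
Let $G$ be a simply connected complex semisimple group, considered as a real group. Then $\rho=2\rho_c$, and $S$ is a multiple of $V_{\rho_c}$. If a unitary representation contains the $K$-type $V_{\rho_c}$, then $\rho_c$ is one of its spin types. So $\re\Lambda\in\frac12\conv(W\rho)$.
\end{exam}

We will use the Parthasarathy--Ranga Rao--Varadarajan property, proved by Kumar and Mathieu \cite{Ku,Ma}. If $\gamma$ and $\gamma'$ are extremal weights of two irreducible $\kk$-modules, then their tensor product contains the irreducible module with extremal weight $\gamma+\gamma'$.

\begin{prop}\label{sharp}
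Let $\tau$ be a spin type of some $(\g,K)$-module. Then $\tau$ is a spin type of an irreducible unitary representation with infinitesimal character $\tau$.
\end{prop}

\begin{proof}
Choose a $\theta$-stable Borel subalgebra $\mathfrak b\supset\h$ for which $\tau$ is dominant, and write $\rho=\rho_c+\rho_n$. Then $\rho_n$ is the highest weight of a component of $S$, and $\mu=\tau-\rho_c+\rho_n$ is a dominant weight of $K$. The module $A_{\mathfrak b}(\tau-\rho)$ is unitary, has infinitesimal character $\tau$, and contains $V_\mu$ in its bottom layer \cite[Chapters V and IX]{KV}. Finally, $V_\mu\otimes S$ contains $V_{\mu-\rho_n}=\pi_\tau$.
\end{proof}

\section{Unitarily small representations}

Let $\pm\beta_1,\ldots,\pm\beta_m$ be the nonzero weights of $\tg$ in $\p$, counted with multiplicities. Consider the $W_K$-invariant zonotope
$$Z=\Big\{\sum_jb_j\beta_j\ ;\ -1\leq b_j\leq1\Big\}.$$
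The weights of $S$ are the points $\frac12\sum\pm\beta_j$, and they lie in $\frac12Z$. We denote by $\mu_z$ the component of a weight $\mu$ in the center of $\g$.

\begin{defi}\label{defsmall}
The $K$-type $V_\mu$ is \emph{unitarily small} if $\mu\in\mu_z+Z$.
\end{defi}

This is one of the equivalent definitions of \cite[Section 6]{SV}. The passage from the convex Dirac inequality to Theorem \ref{C} is the one foreseen there. It rests on the following lemma, of which we give a proof.

\begin{lem}\label{small}
Let $V_\mu$ be unitarily small. There is a component $\pi_\tau$ of $V_\mu\otimes S$ such that
\begin{enumerate}
\item $\tau\in\mu_z+\conv(W\rho)$,
\item every $K$-type of $\pi_\tau\otimes S$ is unitarily small.
\end{enumerate}
\end{lem}

\begin{proof}
Among the expressions $\mu-\mu_z=\sum b_j\beta_j$ with $|b_j|\leq1$, take the one which minimizes $\sum b_j^2$. The constraints are linear, so there is a Lagrange multiplier $\eta\in i\tg_0$ such that $b_j$ is the point of $[-1,1]$ nearest to $\langle\beta_j,\eta\rangle$. After a small perturbation of $\eta$, all the signs $\epsilon_j=\operatorname{sign}\langle\beta_j,\eta\rangle$ are defined, and $\epsilon_jb_j\geq0$. Hence $|b_j-\epsilon_j/2|\leq1/2$.

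The weight $-\frac12\sum\epsilon_j\beta_j$ is the only weight of $S$ at which $\eta$ is minimal. So it is an extremal weight of a component of $S$. Thus $V_\mu\otimes S$ contains the irreducible module with extremal weight $\mu-\frac12\sum\epsilon_j\beta_j$. Its highest weight $\gamma$ lies in $\mu_z+\frac12Z$. We set $\tau=\gamma+\rho_c$.

A highest weight of $\pi_\tau\otimes S$ is the sum of $\gamma$ and of a weight of $S$. It lies in $\mu_z+Z$, which proves the second point.

The roots of $\kk$ and the $\pm\beta_j$ are, together, the restrictions to $\tg$ of the roots of $(\g,\h)$. So $\tau-\mu_z$ is the projection on $i\tg_0$ of a point $\frac12\sum_{\alpha>0}c_\alpha\alpha$ with $|c_\alpha|\leq1$. The set of these points is $\conv(W\rho)$. It is stable under $\theta$, hence under the projection $\frac12(1+\theta)$. This proves the first point.
\end{proof}

\begin{theo}\label{SV57}
Let $X$ be a Hermitian module with infinitesimal character $\Lambda$, containing a unitarily small $K$-type $V_\mu$. If $\re\Lambda\notin\mu_z+\conv(W\rho)$, then the form of $X$ takes both signs on the unitarily small $K$-types.
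\end{theo}

\begin{proof}
Take $\tau$ as in Lemma \ref{small}. Then $\re\Lambda\not\preceq\tau$, so $\sigma_\tau(X)=0$ by Theorem \ref{main}. All the $K$-types which enter the sum (\ref{linear}) are unitarily small, and $V_\mu$ is one of them. So the form cannot have the same sign on all of them.
\end{proof}

\begin{rem}\label{disconnected}
Let $G$ be in Harish-Chandra's class, but not connected. An irreducible Hermitian module restricts to the identity component as a Hermitian module of finite length, with the same infinitesimal character. The group $K$ preserves the weights of $\p$ and acts trivially on the center of $\g$, so the $\kk$-types of a given $K$-type are all unitarily small or none is. Thus Theorems \ref{main} and \ref{SV57} remain true for $G$.
\end{rem}

Theorem \ref{SV57} contains Conjecture 5.7 of \cite{SV}, which is the first point of Theorem \ref{C}. Let us recall the meaning of the second point. For a $K$-type $V_\mu$, choose $\theta$-stable positive roots making $\mu+2\rho_c$ dominant. Let $\lambda_u(\mu)$ be the point of the closed Weyl chamber nearest to $\mu+2\rho_c-2\rho$. It is central exactly when $V_\mu$ is unitarily small. Let $G(\lambda_u)$ be the stabilizer of $\lambda_u$, and let $\Pi_h^{\lambda_u}(G)$ be the set of irreducible Hermitian modules having a lowest $K$-type with $\lambda_u(\mu)=\lambda_u$. Salamanca-Riba and Vogan construct, by cohomological induction, a bijection
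$$\Pi_h^{\lambda_u}(G(\lambda_u))\longrightarrow\Pi_h^{\lambda_u}(G).$$
They prove \cite[Theorem 5.8]{SV} that Conjecture 5.7 implies that this bijection restricts to a bijection between the unitary modules on the two sides. We have proved Conjecture 5.7 for all groups in Harish-Chandra's class, including the groups $G(\lambda_u)$. So Theorem \ref{C} is proved.

\section{Translates of a unitary representation}

In this section we replace $S$ by a finite dimensional representation of $G$. All infinitesimal characters are real. We denote by $x^+\in\h_\R$ the dominant point of the orbit $Ux$, for a fixed $\theta$-stable system of positive roots.

For $x\in i\kk_0$, let $\q(x)$ be the $\theta$-stable parabolic subalgebra defined by $x$, with nilradical $\mathfrak u(x)$, and let $\mathcal L_{\q(x)}$ be the functor of cohomological induction. We use Vogan's classification by lowest $K$-types \cite[Theorem 2.9 and Proposition 4.1]{SV}. Let $X'$ be irreducible with lowest $K$-type $V_{\mu'}$. There are a $\theta$-stable Cartan subalgebra $\h'$ and elements $\lambda'\in i\tg'_0$, $\nu'\in\ag'_0$ with the following properties.

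\begin{enumerate}
\item[(V1)] $(\lambda')^+$ is the point of the closed Weyl chamber nearest to $(\mu'+2\rho_c)^+-\rho$.
\item[(V2)] $X'$ is a subquotient of $\mathcal L_{\q(\lambda')}(Y)$, for a principal series $Y$ with infinitesimal character $\lambda'+\nu'-\rho(\mathfrak u(\lambda'))$. In particular $X'$ has infinitesimal character $\lambda'+\nu'$.
\end{enumerate}

\begin{prop}\label{translate}
Let $X$ be irreducible and unitary, with infinitesimal character $\Lambda$. Let $F$ be a finite dimensional irreducible representation of $G$ with highest weight $\xi\in\h_\R$. Every composition factor $X'$ of $X\otimes F^*$ satisfies
$$\|\Lambda\|^2\leq\|(\lambda')^++\xi\|^2+\|\nu'\|^2.$$
\end{prop}

\begin{proof}
Give $F^*$ an inner product invariant under $\kk_0\oplus i\p_0$. Then $X\otimes F^*$ has a positive definite inner product. Let $\Omega$ and $\Omega_\kk$ be the Casimir elements of $\g$ and $\kk$, and let $\Delta$ denote the diagonal action. We have
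$$\Delta\Omega-\Omega\otimes1-1\otimes\Omega=\big(\Delta\Omega_\kk-\Omega_\kk\otimes1-1\otimes\Omega_\kk\big)+2\sum_jY_j\otimes Y_j.$$
The term in parentheses is Hermitian. The last term is skew-Hermitian, because $Y_j$ is skew-Hermitian on $X$ and Hermitian on $F^*$.

Let $\Lambda'=\lambda'+\nu'$. On the finite dimensional space $\Hom_K(V_{\mu'},X\otimes F^*)$, the left hand side has the real eigenvalue
$$\|\Lambda'\|^2-\|\Lambda\|^2-\langle\xi,\xi+2\rho\rangle.$$
This number is at least the smallest eigenvalue of the Hermitian part.

Put $C(\mu)=\langle\mu,\mu+2\rho_c\rangle$. The eigenvalues of the Hermitian part are of the form $C(\mu')-C(\mu)-C(\phi)$, with $V_\phi\subset F$ and $V_\mu\subset V_{\mu'}\otimes V_\phi$. Since $C(\mu)\leq C(\mu'+\phi)$, such an eigenvalue is at least
$$-2\|\phi\|^2-2\langle\mu'+2\rho_c,\phi\rangle.$$
The weight $\phi$ is the projection on $i\tg_0$ of a weight of $F$. Therefore $\|\phi\|\leq\|\xi\|$ and $\langle\mu'+2\rho_c,\phi\rangle\leq\langle(\mu'+2\rho_c)^+,\xi\rangle$. We obtain
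$$\|\Lambda\|^2-\|\Lambda'\|^2\leq\|\xi\|^2+2\big\langle(\mu'+2\rho_c)^+-\rho,\xi\big\rangle.$$
Projection on the Weyl chamber adds a nonnegative combination of positive roots. So (V1) gives
\begin{equation}\label{second}
\|\Lambda\|^2-\|\Lambda'\|^2\leq\|\xi\|^2+2\langle(\lambda')^+,\xi\rangle.
\end{equation}
As $\|\Lambda'\|^2=\|\lambda'\|^2+\|\nu'\|^2$, this is the required inequality.
\end{proof}

\begin{exam}
Let $X$ be a spherical principal series of $SL(2,\R)$ with nonintegral parameter $\nu>0$, and let $F=\mathbb C^2$. We may take $\lambda'=0$ and $\nu'=\nu-1$. The inequality reads $\nu^2\leq1+(\nu-1)^2$, that is $\nu\leq1$. This is the exact end of the complementary series.
\end{exam}

\noindent{\bf Proof of Theorem \ref{D}.}
Assume that $\langle\Lambda,\alpha^\vee\rangle>1$ for a simple root $\alpha$. Since $X$ is Hermitian and $\Lambda$ is real and dominant, we have $\theta\Lambda=\Lambda$. Let $\xi$ be the sum of the fundamental weights attached to the set $\{\alpha,\theta\alpha\}$. After passing to a finite cover of $G$, it is the highest weight of a representation $F$.

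The weight $\Lambda'=\Lambda-\xi$ is dominant, and it has the same stabilizer in $W$ as $\Lambda$. This stabilizer fixes $\xi$. Translation from $\Lambda$ to $\Lambda'$ is then an equivalence of categories \cite[Chapter VII]{KV}. Let $X'\subset X\otimes F^*$ be the translate of $X$. Inequality (\ref{second}) becomes
$$\langle\Lambda',\xi\rangle\leq\langle(\lambda')^+,\xi\rangle.$$

Put $y=\lambda'+\nu'$, a point of the orbit $U\Lambda'$. Choose $\xi'\in U\xi\cap\h'_\R$ such that $\langle\lambda',\xi'\rangle=\langle(\lambda')^+,\xi\rangle$. The point $\theta\xi'$ also belongs to $U\xi\cap\h'_\R$. Since $\lambda'=\frac12(y+\theta y)$, we get
$$\langle\Lambda',\xi\rangle\leq\tfrac12\big(\langle y,\xi'\rangle+\langle y,\theta\xi'\rangle\big).$$
But $\langle\Lambda',\xi\rangle$ is the maximum of $\langle y,\cdot\rangle$ on $U\xi\cap\h'_\R$. This maximum is attained at a single point, because the stabilizer of $\Lambda'$ fixes $\xi$. Hence $\theta\xi'=\xi'$, and the pair $(y,\xi')$ is conjugate to $(\Lambda',\xi)$.

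It follows that $\q=\q(\xi')$ is a proper $\theta$-stable parabolic subalgebra, and that $y$ is strictly positive on the roots of its nilradical. The same is true of $\theta y$, and so of $\lambda'$. Thus $\q(\lambda')\subset\q$. By (V2) and induction in stages, $X'$ is a subquotient of a module induced from $\q$ in the good range.

In that range, $\mathcal L_\q$ is exact, preserves irreducibility, and commutes with translation by $\xi'$ \cite[Chapters VII and VIII]{KV}. Therefore $X'=\mathcal L_\q(Y')$ for an irreducible module $Y'$, and $X=\mathcal L_\q(Y'\otimes\mathbb C_{\xi'})$, again in the good range. The inducing module is unitary because $X$ is \cite[Theorem 1.3]{V}. The kernel of the finite cover is central and acts trivially on $X$, hence on the inducing module. \hfill$\Box$

\end{document}
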